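\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Trd}{Trd}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Real points of smooth schemes over the integers]{On the Real Points of Smooth Projective Schemes over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

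\begin{abstract}
Good reduction at every prime imposes strong conditions on the complex points of a projective variety over $\Q$. We prove that, in any bounded range of degrees, it imposes none on the homotopy type of the real points. For every finite simplicial complex $\Sigma$ and every $m$, we construct a smooth projective scheme $X$ over $\Z$ and a map $X(\R)\to|\Sigma|$ that is bijective on $\pi_i$ for $i\le m$. The integral points of $X$ are dense in $X(\R)$, and $X$ is rational over every $p$-adic field. In particular, every number of components and every finitely presented fundamental group occurs. It follows that a geometrically rational variety with everywhere good reduction and a dense set of rational points need not be stably rational over $\Q$. We give an explicit example of dimension $23$.
\end{abstract}

\maketitle

\section{Introduction}

A variety over $\Q$ almost always has a prime of bad reduction. It is an old problem to understand the exceptions, see \cite{Ma86} and the introduction of \cite{Sch23}.

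\begin{definition}
A \emph{$\Z$-manifold} is a smooth projective scheme over $\Spec\Z$ with geometrically connected fibres.
\end{definition}

By the work of Abrashkin and Fontaine, the generic fibre of a $\Z$-manifold has $h^{i,j}=0$ whenever $i\ne j$ and $i+j\le3$, see \cite{Ab90,Fo85,Fo93}. In particular $b_1(X(\mathbb C))=b_3(X(\mathbb C))=0$, in every dimension. Schr\"oer excluded Enriques surfaces \cite{Sch23}. For recent work on surfaces and hypersurfaces we refer to \cite{BMP26,Ch26}.

This paper concerns the archimedean side of the problem. The familiar examples, such as split flag varieties, toric varieties and $\overline{M}_{0,n}$, are rational over $\Q$, so their real points form a connected manifold. That the real place can behave differently was shown by Buzzard, answering a question of Poonen \cite{MO1}. Let
\[
q_8(z)=\tfrac12(z,z)
\]
be the quadratic form of the lattice $E_8$. The quadric $\{q_8=0\}\subset\PP^7_\Z$ is smooth because $E_8$ is unimodular, and it has no real points because $E_8$ is definite. This quadric is irrational over $\Q$ for lack of points, and one is led to the following questions. The last one is a form over $\Q$ of the rationality question in \cite{MO2}.
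\begin{itemize}
\item Can the real locus of a $\Z$-manifold have more than one component?
\item Is there an analogue for $X(\R)$ of the theorem of Abrashkin and Fontaine, that is, a restriction on its topology in low degrees that holds in all dimensions?
\item Is a geometrically rational $\Z$-manifold with a section stably rational over $\Q$?
\end{itemize}
We answer all three. A continuous map is called an \emph{$m$-equivalence} if it is bijective on $\pi_0$ and on $\pi_i$ for $1\le i\le m$ and all base points.

\begin{theorem}\label{main}
Let $\Sigma$ be a non-empty finite simplicial complex and let $m\ge0$. There is a $\Z$-manifold $X$ such that
\begin{enumerate}
\item there is an $m$-equivalence $X(\R)\to|\Sigma|$,
\item the set $X(\Z)=X(\Q)$ is dense in $X(\R)$,
\item $X$ is rational over every $\Q_p$ and over every totally imaginary number field.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
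Every finitely presented group is the fundamental group of the connected real locus of a $\Z$-manifold. For every $s\ge2$ there is a geometrically rational $\Z$-manifold $X$ whose real locus has exactly $s$ components, each containing a dense set of integral points. Such an $X$ is not stably rational over $\Q$, and its Chow group of zero-cycles of degree zero over $\Q$ surjects onto $(\Z/2)^{s-1}$.
\end{corollary}

The dimensions in Theorem \ref{main} are large. If one only asks for a disconnected real locus, there is a much smaller example.

\begin{theorem}\label{small}
The $23$-dimensional variety
\[
q_8(z_1)=1-y,\qquad q_8(z_2)=y(1-x),\qquad q_8(z_3)=x(1-x)(y-x)
\]
is birational over $\Q$ to the generic fibre of a $\Z$-manifold whose real locus has exactly two components.
\end{theorem}

One related problem is not settled here. All our examples have integral points, so they do not decide Dalawat's question whether a smooth proper scheme over $\Z$ can violate the Hasse principle \cite{MO3}.

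We use the classical device of replacing an inequality $f\ge0$ by an equation $q(z)=f$ with $q$ definite. Over $\Z$ it meets two obstacles. First, the divisors of the functions $f$ cannot be moved into general position, and they typically share components. Second, there are very few constants: at most three sections of $\PP^1_\Z$ are pairwise disjoint, and any two of the three closed arcs that they bound in $\PP^1(\R)$ meet.

The paper has the following structure. In Section \ref{generalities} we introduce definite divisors and show, using Clifford algebras, that a divisor becomes definite once it has been used in an equation $q(z)=f$. This removes the first obstacle. In Section \ref{walls} we attach a $\Z$-manifold to a combinatorial datum, called a wall structure, and describe its real locus. Section \ref{operations} shows how to form unions and intersections within this framework. In Section \ref{pentagons} we remove the second obstacle by means of two disjoint pentagons in $\overline M_{0,5}(\R)$. The main theorems are proved in Section \ref{proofs}.

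\section{Generalities on definite divisors}\label{generalities}

Let $Y$ be a $\Z$-manifold with function field $K$. Divisors are always taken on the regular scheme $Y$, and $\OO_Y(-\Delta)$ is viewed as a subsheaf of $K$. A finite family of effective divisors is \emph{transversal} if, for every $k\ge1$, the intersection of any $k$ members is empty or smooth over $\Z$ of codimension $k$. The members need not be connected. If we blow up the intersection of two members, we obtain a $\Z$-manifold on which the strict transforms and the exceptional divisor again form a transversal family.

We say that $f\in K^*$ \emph{has a sign} at $y\in Y(\R)$ if $f=u\sigma$, where $u$ is a unit at $y$ and $\sigma$ is a sum of squares in $K$. The sign is then that of $u(y)$. It is well defined, because every neighbourhood of $y$ in $Y(\R)$ is Zariski dense. It is locally constant in $y$ and compatible with pullback by dominant morphisms of $\Z$-manifolds.

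\begin{definition}
A divisor $\Delta$ on $Y$ is \emph{definite} if there are a positive definite symmetric bilinear space $(V,b)$ over $\Q$, with $V\neq0$, and a locally free $\OO_Y$-submodule $\mathcal W\subset V\otimes K$ of rank $\dim V$, such that $b$ induces a perfect pairing
\[
\mathcal W\times\mathcal W\longrightarrow\OO_Y(-\Delta).
\]
\end{definition}

\begin{lemma}\label{definite}
The definite divisors form a subgroup of $\Div(Y)$ containing $2\Div(Y)$. They remain definite under pullback by dominant morphisms of $\Z$-manifolds. A local equation of a definite divisor at a real point has a sign at that point.
\end{lemma}

\begin{proof}
Sums are realized by tensor products, and $2A$ is realized by $V=\Q$ and $\mathcal W=\OO_Y(-A)$. Since $-\Delta=\Delta-2\Delta$, we get a subgroup. The claim on pullbacks is clear.

Let $\delta$ be a local equation of $\Delta$ at a real point $y$. The symmetric form $b/\delta$ is non-degenerate on the fibre of $\mathcal W$ at $y$, so $b(e,e)/\delta$ is a unit at $y$ for some local section $e$. Diagonalizing $b$ over $\Q$ shows that $b(e,e)$ is a sum of squares in $K$.
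\end{proof}

For the rest of this section, fix $f\in K^*$ such that
\begin{equation}\label{divf}
\divi(f)=D+\Delta,
\end{equation}
where $D$ is an effective divisor that is smooth over $\Z$ and $\Delta$ is definite. Choose $(V,b,\mathcal W)$ for $\Delta$ and an integer $k\ge1$, and put
\[
\mathcal M=\OO_Y(-\Delta),\qquad \mathcal E=\mathcal W\otimes_\Z E_8^{\oplus k},\qquad N=\operatorname{rank}\mathcal E=8k\dim V .
\]
Let $q$ be the positive definite quadratic form on $V\otimes E_8^{\oplus k}$ whose polar form is the tensor product of the two bilinear forms. As $E_8$ is even and unimodular, $q$ maps $\mathcal E$ to $\mathcal M$, and its polar form $\mathcal E\times\mathcal E\to\mathcal M$ is perfect. The function $f$ is a section of $\mathcal M$ with zero scheme $D$. In the bundle of lines of $\mathcal E\oplus\OO_Y$ we define the flat quadric bundle
\begin{equation}\label{quadric}
\pi\colon X=\{(z:w)\mid q(z)=fw^2\}\longrightarrow Y .
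\end{equation}
Locally we write $f=\mu s$, where $\mu$ generates $\mathcal M$ and $s$ is an equation of $D$. The equation of $X$ then reads $q(z)/\mu=sw^2$.

\begin{lemma}\label{smooth}
The scheme $X$ is a $\Z$-manifold, and the following hold.
\begin{enumerate}
\item If $D,D_1,\dots,D_l$ is a transversal family, then so is $\pi^*D_1,\dots,\pi^*D_l$.
\item Over $Y(\R)\setminus D$, the real locus of $X$ is an $S^{N-1}$-bundle on the set where $f$ is positive, and is empty elsewhere. The real points over $D$ form a closed submanifold of codimension $N$ in $X(\R)$.
\item If $Y(\Q)$ is dense in $Y(\R)$, then $X(\Q)$ is dense in $X(\R)$.
\item Let $F$ be $\Q_p$ or a totally imaginary number field. If $Y$ is rational over $F$, then so is $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $z\ne0$ the map $\pi$ is smooth, in every characteristic, since the polar form is perfect. Where $z=0$ we have $w\ne0$ and $s=0$, and the differential of the equation is $-w^2ds\neq0$. So $X$ is smooth over $\Z$, and the fibres of $\pi$ are geometrically connected. The same computation applies over each intersection of some of the $D_i$. This proves (1).

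At a real point the form $q/\mu$ is non-degenerate and is a limit of definite forms. Hence it is definite, with the sign of $\mu$. So all real points of $X$ lie in the chart $w=1$, and those over $D$ are given by $z=0$. Near the latter, the $N$ coordinates of $z$ are part of a coordinate system on $X(\R)$. This proves (2).

Over a dense open subset of $Y_\Q$, the chart $w=1$ is given by $q(z)=f(y)$ with the constant form $q$. By the Hasse--Minkowski theorem, $q$ represents every positive rational number. A real sphere $q(z)=c$ with one rational point has a dense set of them, and (3) follows. Finally, $q$ is isotropic over $F$ since $N\ge5$. So the generic fibre of $\pi_F$ is a smooth quadric with a rational point, which gives (4).
\end{proof}

The divisor $\pi^*D$ is singular along $z=0$. Blowing up this locus would insert real projective spaces into $X(\R)$ and change its fundamental group. The next proposition makes the blow-up unnecessary. It uses the factorization of a quadratic form by Clifford multiplication, as in \cite{ABS64}.

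\begin{proposition}\label{clifford}
If $D_0$ is a union of connected components of $D$, then $\pi^*D_0$ is definite.
\end{proposition}

\begin{proof}
{\bf Step 1.} \emph{Two lattices in the Clifford algebra.}
Let $C=C^+\oplus C^-$ be the Clifford algebra of $q$ over $\Q$, with the convention $z^2=q(z)$. It is central simple, as $N$ is even. Let $x\mapsto x^*$ be the anti-automorphism fixing all vectors, and put
\[
\beta(x,y)=\Trd(x^*y).
\]
The monomials in an orthogonal basis for $q$ form an orthogonal basis for $\beta$ with positive norms. Thus $\beta$ is positive definite and $C^+\perp C^-$. For a vector $z$ we have
\begin{equation}\label{adjoint}
\beta(zx,y)=\beta(x,zy),\qquad \beta(zx,zy)=q(z)\beta(x,y).
\end{equation}
Inside $C\otimes K$ consider the $\OO_Y$-modules
\[
\mathcal C^+=\sum_{i\ge0}\mathcal M^{-i}\mathcal E^{2i},\qquad
\mathcal C^-=\sum_{i\ge0}\mathcal M^{-i}\mathcal E^{2i+1}.
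\]
Locally, $(\mathcal E,q/\mu)$ is a non-singular quadratic module of even rank. Its Clifford algebra is therefore an Azumaya algebra \cite[Chapter IV, \S2]{Kn91}, and the reduced trace pairing on it is perfect. Put $K'=K[\rho]/(\rho^2-\mu)$. The map $z\mapsto z/\rho$ embeds this algebra in $C\otimes K'$, compatibly with the reduced traces and the anti-automorphisms. The images of its even and odd parts are $\mathcal C^+$ and $\rho^{-1}\mathcal C^-$. So the modules $\mathcal C^\pm$ are locally free, and
\[
\beta\colon\mathcal C^+\times\mathcal C^+\to\OO_Y,\qquad
\beta\colon\mathcal C^-\times\mathcal C^-\to\mathcal M
\]
are perfect.

{\bf Step 2.} \emph{A modification along $\pi^*D_0$.}
We pull these modules back to $X$ without changing the notation. For a local generator $(z,w)$ of the tautological line bundle, define
\[
\mathcal W'=z\,\mathcal C^++\OO_X(-\pi^*D_0)\,\mathcal C^-\subset\mathcal C^- .
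\]
This does not depend on the generator. We claim that $\mathcal W'$ is locally free and that $\beta$ is a perfect pairing on it with values in $\OO_X(-\pi^*\Delta-\pi^*D_0)$. Away from $\pi^*D_0$ this is Step~1. So we work in the local ring of a point over $D_0$, where
\[
\mathcal W'=z\,\mathcal C^++s\,\mathcal C^-\qquad\text{and}\qquad q(z)=\mu sw^2 .
\]

Assume that $w$ is a unit. For $y\in\mathcal C^-$ we have $zy/\mu\in\mathcal C^+$ and $z\cdot(zy/\mu)=sw^2y$. Hence $\mathcal W'=z\,\mathcal C^+$, and the claim follows from \eqref{adjoint}.

Otherwise $z$ is non-zero in the fibre of $\mathcal E$, and there is $z'\in\mathcal E$ with $zz'+z'z=\mu$. Since $z^2/\mu\equiv0$ modulo $s$, left multiplication by $zz'/\mu$ is an idempotent endomorphism of $\mathcal C^-/s\,\mathcal C^-$. Its image $L$ is a direct summand. By the relation $zz'+z'z=\mu$, it equals both the image of $z\,\mathcal C^+$ and the kernel of
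\[
z/\mu\colon\mathcal C^-/s\,\mathcal C^-\longrightarrow\mathcal C^+/s\,\mathcal C^+ .
\]
By \eqref{adjoint}, this means that $L=L^\perp$ for the perfect form $\beta/\mu$. Now $\mathcal W'$ is the preimage of $L$ in $\mathcal C^-$. A basis of $\mathcal C^-$ adapted to $L$ shows that $\mathcal W'$ is free. Its dual lattice for $\beta/\mu$ is $s^{-1}$ times the preimage of $L^\perp$, which is $s^{-1}\mathcal W'$. This proves the claim.

Thus $\pi^*\Delta+\pi^*D_0$ is definite. By Lemma \ref{definite}, so is $\pi^*D_0$.
\end{proof}

\section{Combinatorial description of real loci}\label{walls}

In this section we give a criterion for a system of inequalities to be realized by a $\Z$-manifold. We represent the elements of $\F_2$ by $0$ and $1$.

\begin{definition}\label{wallstructure}
A \emph{wall structure} of rank $r$ on a $\Z$-manifold $Y$ consists of functions $f_1,\dots,f_r\in K^*$, a transversal family of non-empty divisors, called the \emph{walls}, and a label $\nu(D)\in\F_2^r$ for each wall $D$, such that
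\begin{enumerate}
\item the divisor $\divi(f_j)-\sum_D\nu_j(D)D$ is definite for every $j$,
\item walls with a common point have linearly independent labels.
\end{enumerate}
By Lemma \ref{definite}, every $f_j$ has a sign at each real point outside the walls. The \emph{chamber} $\Omega\subset Y(\R)$ is the set of points outside the walls at which all $f_j$ are positive.
\end{definition}

The chamber is a union of connected components of the complement of the walls. By (2), all labels are non-zero. So a wall structure of rank $0$ has no walls, and its chamber is $Y(\R)$.

\begin{proposition}\label{realization}
Let $Y$ be a $\Z$-manifold that is rational over $\Q$, and let $\Omega\neq\emptyset$ be the chamber of a wall structure on $Y$. For every $m$ there are a $\Z$-manifold $X$, with properties {\rm(2)} and {\rm(3)} of Theorem \ref{main}, and an $m$-equivalence $X(\R)\to\Omega$.
\end{proposition}

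\begin{proof}
Properties (2) and (3) of Theorem \ref{main} hold for $Y$. They are preserved by smooth blow-ups and, by Lemma \ref{smooth}, by passing to a bundle \eqref{quadric}. It suffices to show that these operations can lower a positive rank $r$ by one, with an $m$-equivalence from the new chamber to the old one. Call a wall \emph{odd} if the first coordinate of its label is $1$, and \emph{even} otherwise.

{\bf Step 1.} \emph{Separation of the odd walls.}
Suppose that two odd walls $D_a$ and $D_b$ meet. Blow up $D_a\cap D_b$, keep the labels on the strict transforms, and give the exceptional divisor $E$ the label $\nu(D_a)+\nu(D_b)$. Condition (1) of Definition \ref{wallstructure} is preserved, since $2E$ is definite. A point of $E$ lies on at most one of the strict transforms of $D_a$ and $D_b$, whereas its image lies on both $D_a$ and $D_b$. Therefore condition (2) is preserved too. The complement of the walls, and hence the chamber, does not change. As $E$ is even, the number of intersecting pairs of odd walls drops. We may thus assume that the odd walls are pairwise disjoint.

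{\bf Step 2.} \emph{Removal of the odd walls.}
Let $D$ be the sum of the odd walls. Then $f_1$ satisfies \eqref{divf}. Form the bundle $\pi\colon X\to Y$ of \eqref{quadric} with $N\ge m+2$. On $X$ we take the functions $f_2,\dots,f_r$. As walls we take the preimages of the even walls, and we delete the first coordinate of their labels. These walls are transversal by Lemma \ref{smooth}. Condition (2) holds because the deleted coordinates were zero. Condition (1) holds because the preimage of each odd wall is definite, by Proposition \ref{clifford}. So we have a wall structure of rank $r-1$. Let $\Omega'$ be its chamber.

{\bf Step 3.} \emph{Comparison of the chambers.}
Let $\overline\Omega$ be the closure of $\Omega$ in the complement of the even walls in $Y(\R)$. The sign of $f_1$ changes across $D$, so locally $\Omega$ occupies at most one side of $D(\R)$. Hence $\overline\Omega$ is a manifold with boundary whose interior is $\Omega$, and the inclusion $\Omega\subset\overline\Omega$ is a homotopy equivalence.

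We have $\Omega'\setminus\pi^{-1}(D)=\pi^{-1}(\Omega)$. By Lemma \ref{smooth}, this is the complement in $\Omega'$ of a closed submanifold of codimension $N$. So it is dense in $\Omega'$, and its inclusion is an $m$-equivalence by general position. In particular $\pi(\Omega')\subset\overline\Omega$. The $S^{N-1}$-bundle $\pi^{-1}(\Omega)\to\Omega$ is an $m$-equivalence as well. It follows that $\Omega'\to\overline\Omega\simeq\Omega$ is an $m$-equivalence.
\end{proof}

\section{Unions and intersections of regions}\label{operations}

To apply Proposition \ref{realization}, we need chambers of arbitrary homotopy type. We build them from pieces of a simpler chamber.

\begin{definition}
Fix a wall structure on $Y$ with chamber $\Omega$. A \emph{system of cuts} is a finite family of pairs $(G_i,g_i)$, with $G_i$ a divisor and $g_i\in K^*$, such that
\begin{enumerate}
\item the walls and the $G_i$ together form a transversal family,
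\item $\divi(g_i)-G_i$ lies in the group generated by the walls and $2\Div(Y)$.
\end{enumerate}
The \emph{region} of the $i$-th cut is the open set $A_i\subset\Omega\setminus G_i$ on which $g_i$ is positive.
\end{definition}

\begin{proposition}\label{formula}
Let $O\subset\Omega$ be obtained from the regions $A_i$ by an expression in $\cup$ and $\cap$ in which every $A_i$ occurs exactly once. Then $O$ is homotopy equivalent to the chamber of a wall structure on a $\Z$-manifold that is birational to $Y\times\PP^n$ for some $n$.
\end{proposition}

The proof rests on two constructions, each of which replaces the cuts $(G_1,g_1)$ and $(G_2,g_2)$ by a single one. Both produce a smooth morphism $p\colon Y'\to Y$ of $\Z$-manifolds, with rational generic fibre, and a wall structure on $Y'$. We write $\Omega'$ for its chamber.

\begin{lemma}\label{gates}
Let $A$ be either $A_1\cup A_2$ or $A_1\cap A_2$. There are such a morphism and such a wall structure, together with a pair $(G',g')$ that forms a system of cuts with the pullbacks of the $(G_i,g_i)$, $i\ge3$, with the following properties. Here $A'$ denotes the region of $(G',g')$.
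\begin{enumerate}
\item $\Omega'$ is an open subset of a real vector bundle over $\Omega$, and its fibres are convex and non-empty.
\item The fibres of $A'\to\Omega$ are convex, and $p(A')=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $Y$ write $g_i=w_i\gamma_i$ for $i=1,2$, where $\gamma_i$ is an equation of $G_i$. The function $w_i$ has a sign at each point of $\Omega$ in the chart. When we describe a real fibre, we choose $w_1$ and $w_2$ positive at the given point.

In both constructions we keep the functions $f_1,\dots,f_r$ and the preimages of the old walls, and add new functions and new walls. Up to the new walls, the divisor of a new function is a combination of the divisors $\divi(g_i)-G_i$. So we can extend the labels of the old walls in such a way that condition (1) of Definition \ref{wallstructure} holds. The labels of the new walls begin with $r$ zeros. Hence condition (2) only has to be checked among the new walls.

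Moreover, the equations of the new divisors involve only $\gamma_1,\gamma_2$ and the fibre coordinates. As the old family is transversal, it suffices to check transversality among the new divisors, treating $\gamma_1$ and $\gamma_2$ as independent variables.

{\bf Case 1.} \emph{The union.}
Let $Y'$ be the $\PP^1$-bundle over $Y$ with function field $K(t)$ whose local fibre coordinate is $t_0=tw_2/w_1$. We add the function $t$ and the two disjoint walls $\{t_0=0\}$ and $\{t_0=\infty\}$, both with label $(0,\dots,0,1)$. Put
\[
g'=g_1+tg_2=w_1(\gamma_1+t_0\gamma_2),
\]
and let $G'$ be given by $\gamma_1+t_0\gamma_2=0$, or by $t_0^{-1}\gamma_1+\gamma_2=0$ near infinity. This divisor is smooth and transversal to the two new walls. The fibre of $\Omega'$ is $\{t_0>0\}$. The fibre of $A'$ is the interval $\{t_0>0,\ \gamma_1+t_0\gamma_2>0\}$, which is non-empty exactly if $\gamma_1>0$ or $\gamma_2>0$.

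{\bf Case 2.} \emph{The intersection.}
Consider the $\PP^2$-bundle over $Y$ with function field $K(v,\tau)$ whose local homogeneous coordinates are
\[
(v_1:v_2:\tau_0)=(vw_1:w_2:\tau).
\]
Let $Y'$ be its blow-up along the two disjoint sections $\{v_i=\tau_0=0\}$, $i=1,2$, with exceptional divisors $E_1$ and $E_2$. We add the three functions
\[
v=\frac{w_2v_1}{w_1v_2},\qquad
vg_1-\tau=\frac{w_2}{v_2}(v_1\gamma_1-\tau_0),\qquad
g_2-\tau=\frac{w_2}{v_2}(v_2\gamma_2-\tau_0).
\]
Let $V_i$, $F_i$ and $G'$ be the strict transforms of $\{v_i=0\}$, $\{v_i\gamma_i=\tau_0\}$ and $\{\tau_0=0\}$, and put $g'=\tau$. Locally over $Y$ we have $\divi(g')=G'+E_1-V_2+\divi(w_2)$. The new walls, and the parities of the orders of the new functions along them, are as follows.
\[
\begin{array}{c|c|c|c|c|c}
V_1&V_2&F_1&F_2&E_1&E_2\\
\hline
(1,0,0)&(1,1,1)&(0,1,0)&(0,0,1)&(1,1,0)&(1,1,0)
\end{array}
\]
Up to exchanging the indices $1$ and $2$, every point of $Y'$ is covered by one of the following cases.
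\begin{itemize}
\item On $\tau_0=1$ the equations are $v_1$, $v_2$, $v_1\gamma_1-1$ and $v_2\gamma_2-1$.
\item On $v_2=1$, $\tau_0=v_1u$, the divisors $E_1,G',F_1,F_2$ are given by $v_1$, $u$, $\gamma_1-u$ and $\gamma_2-v_1u$. No other new divisor meets this chart.
\item On $v_2=1$, $v_1=\tau_0u$, near $u=0$, the divisors $E_1,V_1,F_2$ are given by $\tau_0$, $u$ and $\gamma_2-\tau_0$. No other new divisor meets $u=0$.
\end{itemize}
In each case the equations that vanish at a given point have independent differentials, in every characteristic. This proves transversality.

The intersections $V_1\cap F_1$, $V_2\cap F_2$, $E_1\cap E_2$, $E_1\cap V_2$ and $E_2\cap V_1$ are empty. So a set of new walls with a common point is contained in one of
\[
\{V_1,V_2\},\quad\{E_1,V_1,F_2\},\quad\{E_2,V_2,F_1\},\quad\{E_1,F_1,F_2\},\quad\{E_2,F_1,F_2\}.
\]
By the table, each of these sets has independent labels.

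Finally, in the chart $v_2=1$ the fibre of $\Omega'$ is the non-empty convex set
\[
\{(v_1,\tau_0)\mid v_1>0,\ \tau_0<v_1\gamma_1,\ \tau_0<\gamma_2\}.
\]
The fibre of $A'$ is its intersection with $\{\tau_0>0\}$. This is non-empty exactly if $\gamma_1>0$ and $\gamma_2>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formula}]
We use induction on the number of cuts. If there is just one cut $(G,g)$, we add $g$ to the functions and $G$ to the walls, with label $(0,\dots,0,1)$, and extend the old labels according to $\divi(g)$. This is a wall structure with chamber $O$.

Otherwise, after renumbering, the expression contains $A_1\cup A_2$ or $A_1\cap A_2$. Apply Lemma \ref{gates}. Define $O'\subset\Omega'$ by substituting $A'$ for this subexpression and the preimage of $A_i$ for each remaining $A_i$. Over a point $y\in\Omega$, membership in the $A_i$ with $i\ge3$ is fixed. Hence the fibre $O'_y$ is $\emptyset$, $A'_y$ or $\Omega'_y$. It is convex, and it is non-empty exactly if $y\in O$. Since $O'$ is open, a partition of unity gives a section of $O'\to O$, and $O'$ retracts linearly onto this section. So $O'\simeq O$, and $O'$ is defined by one cut fewer.
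\end{proof}

\section{The two pentagons}\label{pentagons}

The surface $\overline M_{0,5}$ is the blow-up of $\PP^1\times\PP^1$, with coordinates $x,y$, in the sections $(0,0)$, $(1,1)$ and $(\infty,\infty)$. Its boundary consists of the exceptional curves $E_0,E_1,E_\infty$ and the strict transforms of the diagonal and of the lines $x=a$ and $y=a$, for $a\in\{0,1,\infty\}$. These ten curves form a transversal family. They divide the real locus into twelve pentagons, see \cite{De99}. We need two of them:
\[
P=\{0<x<y<1\}\qquad\text{and}\qquad P'=\{x>1,\ y<0\}.
\]
Their closures are disjoint, already in $\PP^1(\R)\times\PP^1(\R)$. Such a pair of pentagons also underlies the cellular integrals for $\zeta(2)$ in \cite{Br16}.

\begin{proposition}\label{interval}
There is a $\Z$-manifold $S$, rational over $\Q$, with a wall structure and a system of two cuts, such that the chamber and the two regions are contractible and the regions are disjoint.
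\end{proposition}

\begin{proof}
Let $S$ be the blow-up of $\overline M_{0,5}$ in the section $(1,0)$. Let $G'$ be the new exceptional curve and $G$ the strict transform of the diagonal. We take the functions
\[
f_1=x,\qquad f_2=1-y,\qquad f_3=y(1-x).
\]
They have even order along $G$ and $G'$. The walls are the other nine boundary curves, labelled by the parities of the orders of the $f_j$:
\[
\begin{array}{c|ccc}
a&x=a&y=a&E_a\\
\hline
0&(1,0,0)&(0,0,1)&(1,0,1)\\
1&(0,0,1)&(0,1,0)&(0,1,1)\\
\infty&(1,0,1)&(0,1,1)&(1,1,0)
\end{array}
\]
No three walls meet, and no label is zero. The pairs with equal labels are
\[
(x=1,\ y=0),\qquad (x=\infty,\ E_0),\qquad (y=\infty,\ E_1).
\]
In each pair the two curves are disjoint on $S$. So we have a wall structure.

Put $u=(1-x)/y$. In the coordinates $(x,u)$, the complement of the walls is the affine plane minus the lines $x=0$, $u=0$ and $x+u=1$. The curve $G'$ becomes $x=1$. Since $f_2=(x+u-1)/u$ and $f_3=(1-x)^2/u$, the chamber is the convex set
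\[
\Omega_S=\{x>0,\ u>0,\ x+u>1\}.
\]
The pairs $(G,y-x)$ and $(G',x-1)$ form a system of cuts. Their regions are $P$ and $P'$.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
If $|\Sigma|$ is contractible, take $X=\Spec\Z$. Otherwise, replace $\Sigma$ by its barycentric subdivision and number the vertices. Let $I$ be the set of pairs $\{i,j\}$ of distinct vertices that do not span an edge. A set of vertices spans a simplex exactly if it contains no element of $I$. Every vertex lies in some element of $I$, since otherwise $\Sigma$ would be a cone.

Let $Y=\prod_{e\in I}S$, with $S$ as in Proposition \ref{interval}. Pulling back the functions, walls and cuts from all factors gives a wall structure on $Y$, with chamber $\Omega=\prod_{e\in I}\Omega_S$, and a system of cuts. For $e=\{i,j\}\in I$ with $i<j$, let $A_{e,i}$ and $A_{e,j}$ be the preimages in $\Omega$ of $P$ and $P'$ under the projection to the factor $e$. These are the regions of the cuts. Put
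\[
O_i=\bigcap_{e\ni i}A_{e,i}\qquad\text{and}\qquad O=\bigcup_iO_i .
\]

Let $\sigma$ be a non-empty set of vertices. If $\sigma$ contains some $e\in I$, then $\bigcap_{i\in\sigma}O_i$ is empty, because $P\cap P'=\emptyset$. Otherwise this intersection is a product of copies of $\Omega_S$, $P$ and $P'$, and so is contractible. The nerve of the open cover $(O_i)$ is therefore $\Sigma$, and the nerve theorem \cite[Corollary 4G.3]{Ha02} gives $O\simeq|\Sigma|$.

Every region $A_{e,i}$ occurs exactly once in the definition of $O$. By Proposition \ref{formula}, the space $|\Sigma|$ is homotopy equivalent to the chamber of a wall structure on a $\Z$-manifold that is rational over $\Q$. Proposition \ref{realization} now yields $X$. The equality $X(\Z)=X(\Q)$ holds by properness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main} to a triangulated presentation complex of the group, or to a set of $s$ points. The number of real components of a smooth projective variety is a birational invariant \cite[\S3.4]{BCR98}, and it does not change under products with projective spaces. So for $s\ge2$ the variety $X$ is not stably rational, even over $\R$.

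For a zero-cycle on $X_\R$, the number of real points on a given component, counted with multiplicity and modulo $2$, is invariant under rational equivalence \cite{CI81}. This maps the Chow group of zero-cycles of degree zero on $X_\Q$ to the subgroup of $(\Z/2)^s$ of vectors with sum zero. The map is onto, since every component contains a rational point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Here we only need to control $\pi_0$, so we can use blow-ups in place of Proposition \ref{clifford}. Put
\[
h_1=1-y,\qquad h_2=y(1-x),\qquad h_3=x(1-x)(y-x).
\]
Suppose that $Y$ is a $\Z$-manifold dominating $\overline M_{0,5}$, with a transversal family such that each $\divi(h_j)$ is a combination of its members. Initially $Y=\overline M_{0,5}$ with its boundary. Let $h$ be one of the $h_j$. As in Step~1 of the proof of Proposition \ref{realization}, we blow up until the members with odd coefficient in $\divi(h)$ are pairwise disjoint. Then $\divi(h)=D+2A$ with $D$ smooth. We form the bundle \eqref{quadric} with $\mathcal E=E_8\otimes\OO_Y(-A)$ and blow it up along the smooth subscheme $\{z=0\}\cong D$.

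Away from this centre, the bundle is smooth over $Y$. Near the centre, we obtain \'etale coordinates on the bundle from \'etale coordinates on $Y$ adapted to the family, by replacing the equation $s$ of $D$ with the eight coordinates of $z$. In these coordinates $s=q_8(z)$. Since the quadric $\{q_8=0\}\subset\PP^7_\Z$ is smooth, the strict transforms of the preimages of the members, together with the exceptional divisors, form a transversal family. So the procedure can be repeated.

Applying it to $h_1$, $h_2$ and $h_3$ gives a $\Z$-manifold $X$ of relative dimension $2+3\cdot7=23$ with the required function field. Let $X^\circ$ be the preimage of the complement of the boundary of $\overline M_{0,5}$. Then $X^\circ(\R)$ is an $(S^7)^3$-bundle over the set $\{h_1>0,\ h_2>0,\ h_3>0\}$. On this set $y<1$. If $y>0$, then $h_2>0$ means $x<1$, and $h_3>0$ then means $0<x<y$. If $y<0$, then $h_2>0$ means $x>1$, and $h_3>0$ is automatic. So the set is $P\cup P'$.

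As $X^\circ(\R)$ is dense in $X(\R)$, the latter has at most two components. Its image in $\PP^1(\R)\times\PP^1(\R)$ is the union of the disjoint closed sets $\overline P$ and $\overline{P'}$. Hence it has exactly two.
\end{proof}

\end{document}
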